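\documentclass{article}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ver}{Ver}

\begin{document}

\title{Burnside groups of exponent four and the growth of their orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $2^{b(n)}$ be the order of the free Burnside group of exponent four on $n$
generators. In 1982 Mann showed that $b(n)\le\frac12(4+2\sqrt2)^n$. We prove
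that this estimate is sharp up to a constant factor: one has
$b(n)\ge\frac17(4+2\sqrt2)^n$ for every $n$, and the constant $\frac17$ can be
replaced by $\frac{\sqrt2}{8}-o(1)$. The proof rests on an explicit group of
matrices of exponent four, whose entries lie in a commutative algebra of the
tensor category $\Ver_4$ of Benson and Etingof. The Lie algebra attached to
this group obeys the rules of the vector product in three-space, and the
dimensions of its homogeneous components are bounded below by means of the
Pell numbers.
\end{abstract}

\section*{Introduction}

The subject of this paper is the size of the free Burnside group $B(n,4)$, the
largest group on $n$ generators in which every element satisfies $g^4=1$.

Burnside \cite{Bur} asked two questions about the groups $B(n,e)$: whether they
are finite and, if so, what their order is. For $e>1$, finiteness for all $n$
is known only when $e=2,3,4,6$. For $e=2,3,6$ the second question is answered
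by a closed formula. The case $e=4$, where finiteness is due to Sanov
\cite{San}, is the exception. Writing $|B(n,4)|=2^{b(n)}$, the known values are
\begin{equation*}
b(1)=2,\quad b(2)=12,\quad b(3)=69,\quad b(4)=422,\quad b(5)=2728,
\end{equation*}
the last three having been found by computer (see \cite{NO} and
\cite[Ch.~6]{VL}).

For general $n$, Gupta and Newman \cite{GN} proved that the nilpotency class of
$B(n,4)$ is at most $3n-2$ when $n\ge3$. Razmyslov \cite{Raz} proved that it is
exactly $3n-2$, by constructing insoluble groups of exponent four. Mann
\cite{Mann} (see also the survey \cite{VZ}) then obtained the estimates
\[
\tfrac12\,4^n\ \le\ b(n)\ \le\ \tfrac12\,(4+2\sqrt2)^n .
\]
To our knowledge, no lower bound within a constant factor of Mann's upper bound
has been given. We supply one, and so determine the order of magnitude of
$b(n)$. Put
\[
N_n=\frac{(4+2\sqrt2)^n-(4-2\sqrt2)^n}{4\sqrt2}.
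\]

\begin{maintheorem}\label{main}
For every $n\ge1$ the following inequalities hold:
\begin{enumerate}[(1)]
\item\label{m1} $b(n)\ \ge\ N_n-4^{n-1}-2^{n-1}+\binom n2+2n+1$;
\item\label{m2} $\frac17(4+2\sqrt2)^n\ \le\ b(n)\ \le\ \frac12(4+2\sqrt2)^n$.
\end{enumerate}
\end{maintheorem}

The upper bound in (\ref{m2}) is Mann's and is only quoted. For $n=1,\dots,5$
the right-hand side of (\ref{m1}) equals $2$, $8$, $46$, $327$, $2373$. We do
not obtain an exact formula for $b(n)$, nor do we prove that $b(n)/N_n$ tends
to $1$.

The idea of producing groups of small exponent from generic matrices subject to
degenerate trace identities belongs to Razmyslov \cite{Raz}, and our groups are
close relatives of his. Here the identities are realized inside an abelian
tensor category, constructed by Benson and Etingof \cite{BE}. Exactness of the
tensor product then gives the linear independence needed for counting.

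The paper is organized as follows.

Section \ref{sec:ver} recalls the properties of the category $\Ver_4$ that we
need and deduces from them a few rules for computing with vectors and matrices.

In Section \ref{sec:group} these rules are used to attach a group of exponent
four to every commutative algebra of the category, and to exhibit a
sufficiently general element of such a group.

Section \ref{sec:lie} studies the Lie algebra containing the leading term of
this element and bounds from below the dimensions of its spaces of multilinear
operations.

In Section \ref{sec:main} we add up these bounds and prove Theorem \ref{main}.

\section{The Verlinde category in characteristic two}\label{sec:ver}

Throughout, $\Bbbk$ is an algebraically closed field of characteristic $2$.
By a \emph{tensor category} we mean a $\Bbbk$-linear abelian rigid symmetric
monoidal category in which every object $X$ has finite length $\ell(X)$ and
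$\Hom(\one,\one)=\Bbbk$. In such a category the tensor product is exact and the
unit object $\one$ is simple. We write $c$ for the symmetry.

\subsection{Definition and properties}

The following statement is the only result that we borrow for the lower bound.

\begin{proposition}[Benson and Etingof]\label{ver}
There exist a tensor category $\Ver_4$, an object $V$ and morphisms
$\iota:\one\to V\otimes V$ and $\omega:V\otimes V\to\one$ such that:
\begin{enumerate}[(i)]
\item $\omega$ and $\iota$ are the evaluation and coevaluation of a
self-duality of $V$;
\item the symmetry of $V\otimes V$ is $c=1+\iota\omega$;
\item the sequence $0\to\one\xrightarrow{\iota}V\otimes V
\xrightarrow{\omega}\one\to0$ is exact.
\end{enumerate}
\end{proposition}

\begin{proof}
This is the category $\mathcal C_2$ of \cite{BE}. By \cite{BEO,Cou} it is the
abelian envelope of a quotient of the category of tilting modules of
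$\mathrm{SL}_2(\Bbbk)$, and $V$ is the image of the natural module. Properties
(i) and (ii), and the equality $\omega\iota=0$, are inherited from that module.
Property (iii) follows because $V\otimes V$ has length two.
\end{proof}

From now on an \emph{algebra} is a commutative associative unital algebra in
$\Ver_4$.

\begin{definition}
For an object $X$ and an algebra $A$ we set
\[
X(A)=\Hom(\one,X\otimes A)=\Hom(X^*,A).
\]
An element of $X(A)$ is \emph{faithful} if the corresponding morphism
$X^*\to A$ is a monomorphism. The elements of the commutative ring $\one(A)$
are called \emph{scalars}.
\end{definition}

A nonzero scalar is faithful. So is the tautological element of $X(A)$, where
$A$ is the symmetric algebra of $X^*$ truncated above any positive degree. A
morphism $f:X_1\otimes\dots\otimes X_m\to Y$ induces a map
$X_1(A)\times\dots\times X_m(A)\to Y(A)$, which is multilinear over the scalars
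and is also denoted by $f$.

\begin{lemma}\label{faithful}
Let $s_i\in X_i(A_i)$ be faithful for $i=1,\dots,m$. If $f\ne0$, then
$f(s_1,\dots,s_m)\ne0$ in $Y(A_1\otimes\dots\otimes A_m)$.
\end{lemma}

\begin{proof}
This element is the composite of $f^*:Y^*\to\bigotimes X_i^*$ with the morphism
$\bigotimes X_i^*\to\bigotimes A_i$, and the latter is a monomorphism.
\end{proof}

In particular, a multilinear identity which holds for elements over every
algebra is an identity between morphisms.

\subsection{Some identities for vectors and matrices}

We fix an algebra $A$ and put $P=V\otimes V$. By self-duality, $P(A)$ is the
ring of endomorphisms of the $A$-module $V\otimes A$. An element $x\in V(A)$ is
a map $A\to V\otimes A$, and we write $\bar x=\omega(x,\cdot)$ for its adjoint.
Thus $\bar xy=\bar yx$ is a scalar, while $x\bar y=x\otimes y$ lies in $P(A)$.

On $P(A)$ the unit is induced by $\iota$, the trace by $\omega$ and the adjoint
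$D\mapsto\bar D$ by $c$. The adjoint reverses products, and property (ii) reads
\begin{equation}\label{bar}
\bar D=D+\tr D .
\end{equation}
By property (iii), the scalars embed in $P(A)$ as the set of all elements of
trace zero. Equivalently, \emph{an element of $P(A)$ is a scalar if and only if
it equals its adjoint}. It is here that $P(A)$ differs from a ring of ordinary
$2\times2$ matrices. We can therefore define the scalars
\[
q(x)=x\bar x,\qquad \det D=D\bar D .
\]

One algebra will be used repeatedly. Let
\[
S=\one\oplus V^*\oplus\Sym^2V^*
\]
be the symmetric algebra of $V^*$ truncated above degree two. By (ii) and
(iii), $\Sym^2V^*\simeq\operatorname{coker}(1+c)\simeq\one$. If $x\in V(S)$ is
the tautological element, then $x\otimes x$ is the projection
$V^*\otimes V^*\to\Sym^2V^*$. Hence $q(x)$ is nonzero, and it spans the
component of degree two of $S$.

\begin{lemma}\label{rules}
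Let $x,y\in V(A)$ and $D,D'\in P(A)$. Then:
\begin{enumerate}[(a)]
\item\label{ra} $x\bar y+y\bar x=\bar xy$, $\ \bar xx=0$ and
$q(x+y)=q(x)+q(y)+\bar xy$;
\item\label{rb} $q(x)y=(\bar xy)x$, $\ q(x)x=0$ and $q(x)^2=0$;
\item\label{rc} $\det(DD')=\det D\det D'$, $\ q(Dx)=q(x)\det D$ and
\[\det(D+D')=\det D+\det D'+\tr(D\bar D');\]
\item\label{rd} $DD'+D'D=\tr D\,\tr D'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first formula of (\ref{ra}) is \eqref{bar} applied to $x\bar y$, and it
implies the other two. For (\ref{rb}) we write $q(x)y=x\bar xy$ and
$q(x)^2=q(x)x\bar x$. Part (\ref{rc}) follows from the definitions and
\eqref{bar}, because scalars are central.

For (\ref{rd}), regard the commutator as a morphism $P\otimes P\to P$. Its
composite with the trace is zero, and it vanishes on $\one\otimes P$ and on
$P\otimes\one$. By (iii) it equals $t\,\iota(\omega\otimes\omega)$ for some
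$t\in\Bbbk$. Let $x,y,z$ be the tautological elements of the three factors of
$S^{\otimes3}$, and take $D=x\bar y$, $D'=y\bar z$. Then
\[
DD'=0,\qquad D'D=q(y)\,\bar xz,\qquad
\tr D\,\tr D'=\bar xy\,\bar yz=q(y)\,\bar xz .
\]
By Lemma \ref{faithful} the scalar $q(y)\,\bar xz$ is nonzero, so $t=1$.
\end{proof}

\begin{remark}
Rule (\ref{rd}) is the commutativity law in the tensor subcategory generated by
$P$, which was studied by Venkatesh \cite{Ven}.
\end{remark}

\section{A family of groups of exponent four}\label{sec:group}

We denote by $M(A)$ the ring of endomorphisms of the $A$-module
$(\one\oplus V)\otimes A$, and we write its elements as block matrices. In this
section we single out a group of units of $M(A)$, and then choose an algebra
over which this group is large.

\subsection{The groups}

\begin{definition}
We let $G(A)$ be the set of the matrices
\[
g(x,D)=\begin{pmatrix}1+q(x)&\bar xD\\ x&D\end{pmatrix},
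\]
where $x\in V(A)$ and $D\in P(A)$ satisfy $D^2=1$ and $\det D=1+q(x)$.
\end{definition}

\begin{proposition}\label{group}
The set $G(A)$ is a group, and $g^4=1$ for every $g\in G(A)$.
\end{proposition}

\begin{proof}
Take $g(x,D)$ and $g(x',D')$ in $G(A)$, and put $q=q(x)$, $q'=q(x')$. We use
Lemma \ref{rules} throughout, and in particular the equalities $qx=q'x'=0$.
The defining conditions give
\[
\bar D=(1+q)D,\qquad \tr D=qD,\qquad (\tr D)D=q,
\]
and similarly for $D'$. Set
\[
x''=(1+q')x+Dx',\qquad C=D+x\bar x',\qquad D''=CD'.
\]
Multiplying the two matrices, we get
\begin{equation}\label{product}
g(x,D)\,g(x',D')=
\begin{pmatrix}
(1+q)(1+q')+\bar xDx' & \big((1+q)\bar x'+\bar xD\big)D'\\
x''&D''
\end{pmatrix}.
\end{equation}
Four verifications show that this matrix lies in $G(A)$.

\emph{The upper left entry.} We have $q(x'')=q+(1+q)q'+\bar xDx'$, so this
entry is $1+q(x'')$.

\emph{The upper right entry.} Since $\bar x''=(1+q')\bar x+(1+q)\bar x'D$,
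\[
\bar x''C=(1+q')\bar xD+(1+q)\bar x'+(\bar x'Dx)\bar x'.
\]
The last term is the adjoint of $(\bar x'Dx)x'=q'Dx$, so it equals
$q'\bar x\bar D=q'\bar xD$. Hence the entry is $\bar x''D''$.

\emph{The determinant.} As $\det(x\bar x')=0$, we have
$\det C=1+q+\bar xDx'$. Therefore $\det D''=(1+q')\det C=1+q(x'')$.

\emph{The square of $D''$.} By Lemma \ref{rules}(\ref{rd}),
\[
C^2=1+(\tr D)\,\bar xx'+(\bar xx')\,x\bar x'=1+0+qq'.
\]
Using the same rule and the equality $q'C=q'D$, we find
\[
(CD')^2=C^2+(\tr C)(\tr D')\,CD'=C^2+q'(\tr C)C=C^2+q'(\tr D)D=1 .
\]

Thus $G(A)$ is closed under multiplication, and it contains $g(0,1)=1$.
Formula \eqref{product} gives
\[
g(x,D)^2=g\big((1+D)x,\ 1+qD\big).
\]
Now $qD(1+D)x=0$, and $q\big((1+D)x\big)=q(1+D)(1+\bar D)=q(1+D)^2=0$. Squaring
once more therefore yields $g(0,1)$. In particular every element of $G(A)$ has
an inverse in $G(A)$.
\end{proof}

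\subsection{A general element}\label{sec:generic}

Let $B=S\otimes\Bbbk[\gamma]/(\gamma^2)$, graded so that the scalar $\gamma$
has degree one. The pair $(x,1+\gamma)$ does not satisfy the condition on the
determinant, but it does so after a deformation of $B$.

\begin{proposition}\label{generic}
There exist an algebra $O$, with a finite decreasing multiplicative filtration
such that $\gr O=B$, and an element $g(x,1+\delta)\in G(O)$, where $x$ and
$\delta$ have positive filtration degree and their components of degree one are
the tautological element of $V(S)$ and $\gamma$.
\end{proposition}

\begin{proof}
Consider the symmetric algebra of $P^*$ truncated above degree two, with
tautological element $\delta$, and put $\tau=\tr\delta$. Lemma
\ref{rules}(\ref{rd}) gives $\tau^2=0$. By \eqref{bar} it follows that
$\delta^2$ equals its adjoint, so it is a scalar. Let $T$ be the quotient of
the algebra by this scalar.

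All composition factors of $T$ are isomorphic to $\one$. The object
$P^*\otimes P^*$ has length four and $(1+c)^2=0$, so $\Sym^2P^*$ has length at
least two. Dividing by $\delta^2$ lowers this length by at most one. Hence
$\ell(T)\ge1+2+1=4$.

In $S\otimes T$ consider the scalar
\[
\rho=\tau+\det\delta+q(x).
\]
Since $\det\delta=\tau\delta$, each of the three summands has square zero, and
so $\rho^2=0$. Therefore the algebra $O=(S\otimes T)/(\rho)$ satisfies
\[
\ell(O)\ \ge\ \tfrac12\,\ell(S\otimes T)\ \ge\ 2\,\ell(S)=\ell(B).
\]
Over $O$ we have $(1+\delta)^2=1$ and
$\det(1+\delta)=1+\tau+\det\delta=1+q(x)$, so $g(x,1+\delta)\in G(O)$.

We filter $O$ by the images of the components of degree at least $j$ of
$S\otimes T$. The lowest term of $\rho$ is $\tau$, so $\gr O$ is a quotient of
$S\otimes(T/\tau T)$. Over $T/\tau T$ the element $\delta$ has trace zero. It
is thus a scalar $\gamma$, which generates this algebra and has square zero.
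Hence $\gr O$ is a quotient of $B$, and comparing lengths gives $\gr O=B$.
\end{proof}

\section{The Lie algebra of leading terms}\label{sec:lie}

We now leave the groups aside and study the commutators among leading terms of
elements like the one just constructed.

\subsection{Definition and identities}

Let $\g=V\oplus\one$. We write the elements of $\g(A)$ as $y+\alpha h$, with
$y\in V(A)$ and $\alpha$ a scalar, and embed $\g(A)$ in $M(A)$ by
\[
y+\alpha h\ \longmapsto\ \begin{pmatrix}0&\bar y\\ y&\alpha\end{pmatrix}.
\]
By Lemma \ref{rules}(\ref{ra}), the commutator of $a=y+\alpha h$ and
$b=z+\beta h$ is
\[
[a,b]=\alpha z+\beta y+(\bar yz)h .
\]
So $\g$ is a Lie algebra, and its bracket $\g\otimes\g\to\g$ is an epimorphism.
It is an analogue of the three-dimensional simple Lie algebra of characteristic
two. We also introduce the symmetric form
$\langle a,b\rangle=\bar yz+\alpha\beta$.

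Over the algebra $B$, with tautological element $x$ and $q=q(x)$, we put
\[
u=x+\gamma h,\qquad\text{so that}\qquad u^2=\gamma x+qh,
\]
the square being taken in $M(B)$. We also put $\theta=q\gamma$. The elements
$u$, $u^2$ and $\theta$ are faithful: they identify $\g^*$, $\g^*$ and $\one$
with the components of $B$ of degrees $1$, $2$ and $3$.

\begin{lemma}\label{identities}
For $a,b,e\in\g(A)$ we have
\begin{equation}\label{triple}
[[a,b],e]=\langle a,e\rangle b+\langle b,e\rangle a .
\end{equation}
If $A$ is a $B$-algebra, then moreover
\begin{gather}
\langle u,u\rangle=0,\qquad \langle u^2,u\rangle=\theta,\qquad
[u^2,a]=[u,[u,a]],\label{small}\\
\theta\,[a,b]=[[a,u^2],[b,u]].\label{theta}
\end{gather}
\end{lemma}

\begin{proof}
With $a,b$ as above and $e=w+\varepsilon h$, the left-hand side of
\eqref{triple} is
\[
(\bar yz)w+\varepsilon(\alpha z+\beta y)+(\alpha\,\bar zw+\beta\,\bar yw)h .
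\]
This equals the right-hand side because $(\bar yz)w=(\bar zw)y+(\bar yw)z$, by
Lemma \ref{rules}(\ref{ra}). The first two formulas in \eqref{small} follow
from $\bar xx=\gamma^2=0$, and the third holds in every ring of characteristic
two.

As $\gamma^2=0$ and $qx=0$, the right-hand side of \eqref{theta} equals
\[
\gamma\,[[a,x],[b,x]]+q\gamma\,[[a,h],[b,h]].
\]
The first bracket is $\alpha(\bar xz)x+\beta(\bar xy)x=q(\alpha z+\beta y)$,
and the second is $(\bar yz)h$.
\end{proof}

\subsection{Multilinear operations}

For $m\ge1$ we let $L_m\subseteq\Hom(\g^{\otimes m},\g)$ be the span of the
multilinear Lie monomials in $m$ variables. It is easier to count in a slightly
larger space.

\begin{definition}
A \emph{standard monomial} of degree $m$ is an operation
\begin{align*}
&\langle a_1,a_2\rangle\cdots\langle a_{m-2},a_{m-1}\rangle\,a_m
&&\text{if $m$ is odd},\\
&\langle a_1,a_2\rangle\cdots\langle a_{m-3},a_{m-2}\rangle\,[a_{m-1},a_m]
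&&\text{if $m$ is even},
\end{align*}
or one obtained from it by permuting the variables. We denote by
$C_m\subseteq\Hom(\g^{\otimes m},\g)$ the span of the standard monomials.
\end{definition}

Applying \eqref{triple} repeatedly to a left-normed Lie monomial, we see that
$L_m\subseteq C_m$.

\begin{lemma}\label{absorb}
The following hold.
\begin{enumerate}[(a)]
\item\label{aa} If $f\in L_m$ with $m\ge3$, and $a,b$ are two new variables,
then $\langle a,b\rangle f\in L_{m+2}$.
\item\label{ab} Any two standard monomials of degree $m$ are congruent modulo
$L_m$. Thus $C_m$ is spanned by $L_m$ and any one standard monomial.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{triple} we have
\begin{equation}\label{moves}
\langle a,e\rangle b\equiv\langle b,e\rangle a\pmod{L_3},\qquad
\langle a,e\rangle[b,e']\equiv\langle b,e\rangle[a,e']\pmod{L_4}.
\end{equation}
These congruences exchange a variable inside a pairing with a variable outside
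all pairings. Such exchanges generate the symmetric group, so (\ref{ab}) holds
for $m\le4$.

Now take five variables $a_1,\dots,a_5$. By the case $m=4$, the class of
\[
\langle a_i,a_j\rangle\,[[a_r,a_s],a_t],\qquad \{i,j,r,s,t\}=\{1,\dots,5\},
\]
modulo $L_5$ depends only on $t$. Call it $\kappa_t$. The Jacobi identity gives
$\kappa_r+\kappa_s+\kappa_t=0$ for any three distinct indices. Comparing two
triples with two common indices shows that all the $\kappa_t$ are equal, and
then $\kappa_t=3\kappa_t=0$. Every Lie monomial of degree at least three has
the form $[[f_1,f_2],f_3]$, so (\ref{aa}) follows by substitution.

By (\ref{aa}), the congruences \eqref{moves} may be multiplied by any number of
pairings of new variables. This proves (\ref{ab}) for all $m$.
\end{proof}

We denote by $p_m$ the Pell numbers, defined by $p_0=0$, $p_1=1$ and
$p_m=2p_{m-1}+p_{m-2}$, so that
\begin{equation}\label{pell}
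p_m=\frac{(1+\sqrt2)^m-(1-\sqrt2)^m}{2\sqrt2}.
\end{equation}
We set $\epsilon_m=1$ for odd $m$ and $\epsilon_m=0$ for even $m$. In a tensor
power of $B$, we write $u_i$ and $\theta_i$ for the elements $u$ and $\theta$
of the $i$-th factor.

\begin{proposition}\label{count}
For every $m\ge1$ we have $\dim C_m\ge(p_m+\epsilon_m)/2$.
\end{proposition}

\begin{proof}
Put $d_m=\dim C_m$, so that $d_1=d_2=1$. We shall prove that for $m\ge3$
\begin{equation}\label{rec}
d_m\ \ge\ 2d_{m-1}+d_{m-2}-\epsilon_{m-1}.
\end{equation}
This suffices, because the numbers $(p_m+\epsilon_m)/2$ have the same initial
values and satisfy \eqref{rec} with equality.

Call the first two variables $a$ and $b$, and consider the linear map
\[
\Delta:C_m\longrightarrow\g(B^{\otimes(m-1)}),\qquad
f\longmapsto f(u_1,u_1,u_2,\dots,u_{m-1}).
\]
We bound its kernel and its image separately.

\emph{The kernel.} Let $K_1$ be the space of the operations $f([a,b],\dots)$
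with $f\in C_{m-1}$, and let $K_2=\langle a,b\rangle C_{m-2}$. Clearly
$K_2\subseteq C_m$. To see that $K_1\subseteq C_m$, by Lemma
\ref{absorb}(\ref{ab}) it is enough to take for $f$ either a Lie monomial or a
standard monomial whose first variable lies outside all pairings. In both cases
the claim follows from \eqref{triple}.

Since $[u_1,u_1]=0$ and $\langle u_1,u_1\rangle=0$, both spaces lie in the
kernel of $\Delta$. The bracket is an epimorphism, so $\dim K_1=d_{m-1}$.
Evaluation at $(u_1^2,u_1,u_2,\dots,u_{m-1})$ annihilates $K_1$ and sends
$\langle a,b\rangle f$ to $\theta_1f(u_2,\dots,u_{m-1})$. By Lemma
\ref{faithful}, this is nonzero when $f\ne0$. Therefore
\[
\dim\ker\Delta\ \ge\ d_{m-1}+d_{m-2}.
\]

\emph{The image.} Let $C'\subseteq C_{m-1}$ be the span of the Lie monomials
together with, if $m-1$ is even, a standard monomial whose first variable lies
in the bracket. By Lemma \ref{absorb}(\ref{ab}),
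$\dim C'\ge d_{m-1}-\epsilon_{m-1}$. In each of these monomials $f'$ the first
variable $s$ occurs in a subterm $[s,w]$. Replacing this subterm by
$[a,[b,w]]$ gives an element $f\in C_m$, and by \eqref{small}
\[
\Delta(f)=f'(u_1^2,u_2,\dots,u_{m-1}).
\]
Evaluation at $(u_1^2,u_2,\dots,u_{m-1})$ is injective by Lemma
\ref{faithful}. Hence $\Delta$ has rank at least $d_{m-1}-\epsilon_{m-1}$, and
\eqref{rec} follows.
\end{proof}

\section{The main theorem}\label{sec:main}

We fix $n$ and denote by $\mathcal L$ the Lie algebra over $\Bbbk$ generated in
$\g(B^{\otimes n})$ by the elements $u_i$ and $u_i^2$, for $i=1,\dots,n$. The
link between the two previous sections is the following.

\begin{proposition}\label{link}
We have $b(n)\ge\dim\mathcal L$.
\end{proposition}

\begin{proof}
Let $A=O^{\otimes n}$, where $O$ is as in Proposition \ref{generic}, with the
tensor product filtration. By exactness, $\gr A=B^{\otimes n}$. Let
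$g_i\in G(A)$ be the element $g(x,1+\delta)$ of the $i$-th factor. By
Proposition \ref{group}, the group $F$ generated by $g_1,\dots,g_n$ is a
quotient of $B(n,4)$.

The filtration of $A$ induces a multiplicative filtration of $M(A)$ by ideals
$M^j$. Since $\Hom(\one,\cdot)$ is left exact, the graded ring
$\bigoplus_jM^j/M^{j+1}$ embeds in $M(B^{\otimes n})$. We have $g_i-1\in M^1$,
and the class of this element modulo $M^2$ is $u_i$.

Put $F^j=F\cap(1+M^j)$ for $j\ge1$. The map $g\mapsto g-1$ identifies
$F^j/F^{j+1}$ with an $\mathbb F_2$-subspace $\Lambda_j$ of the component of
degree $j$ of $M(B^{\otimes n})$. Taking group commutators shows that
$[\Lambda_j,\Lambda_l]\subseteq\Lambda_{j+l}$. Moreover $u_i\in\Lambda_1$, and
$u_i^2\in\Lambda_2$ because $g_i^2-1=(g_i-1)^2$. Hence the $\Bbbk$-span of the
$\Lambda_j$ contains $\mathcal L$, and
\[
b(n)\ \ge\ \log_2|F|=\sum_j\dim_{\mathbb F_2}\Lambda_j\ \ge\ \dim\mathcal L .
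\qedhere
\]
\end{proof}

\subsection{Proof of (1)}

The algebra $B^{\otimes n}$ is graded by the multidegrees
$\nu\in\{0,1,2,3\}^n$, and $\mathcal L$ is the direct sum of its homogeneous
components $\mathcal L_\nu$. Fix $\nu$, and let $m$ be the number of its
entries equal to $1$ or $2$. Let $s_1,\dots,s_m$ be the corresponding elements
$u_i^{\nu_i}$, and let $\Theta$ be the product of the $\theta_i$ with
$\nu_i=3$. Suppose that $m\ge2$. By Lemma \ref{faithful} the map
\[
\Phi_\nu:C_m\longrightarrow\g(B^{\otimes n})_\nu,\qquad
f\longmapsto\Theta\,f(s_1,\dots,s_m)
\]
is injective.

By \eqref{theta}, multiplication by any $\theta_i$ preserves
$[\mathcal L,\mathcal L]$. Therefore
$\Phi_\nu(L_m)\subseteq\mathcal L_\nu$, and Lemma \ref{absorb}(\ref{ab}) gives
\begin{equation}\label{general}
\dim\mathcal L_\nu\ \ge\ \dim C_m-1 .
\end{equation}

We claim that the term $-1$ can be omitted when $m$ is even, provided that
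$m=2$ or some entry of $\nu$ exceeds $1$. For $m=2$ this holds because
$C_2=L_2$. In the other case it is enough to find one standard monomial whose
image lies in $\mathcal L$. If some $\nu_i$ equals $2$, we number the $s_j$ so
that $s_1=u_i^2$ and write
\[
[s_1,s_2]=[u_i,[u_i,s_2]].
\]
If some $\nu_i$ equals $3$, we write instead
\[
\theta_i[s_1,s_2]=[[s_1,u_i^2],[s_2,u_i]].
\]
Either way we obtain a Lie monomial of degree at least three in elements of
$\mathcal L$. By Lemma \ref{absorb}(\ref{aa}), its product with
$\langle s_3,s_4\rangle\cdots\langle s_{m-1},s_m\rangle$ lies in
$[\mathcal L,\mathcal L]$. Multiplying by the remaining factors of $\Theta$
proves the claim.

Combining \eqref{general} and the claim with Proposition \ref{count}, we get
\begin{equation}\label{each}
\dim\mathcal L_\nu\ \ge\ \frac{p_m-\epsilon_m}{2},
\end{equation}
except that we must subtract $1$ when $\nu\in\{0,1\}^n$ and $m$ is even and at
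least $4$. There are $2^{n-1}-1-\binom n2$ such multidegrees. For $m\le1$ the
right-hand side of \eqref{each} is zero, whereas the elements $u_i$ and $u_i^2$
contribute $2n$ to the dimension.

The number of multidegrees with a given value of $m$ is
$\binom nm2^m2^{n-m}=2^n\binom nm$. By \eqref{pell} and the binomial theorem,
\[
\sum_{m=0}^n2^n\binom nm\frac{p_m-\epsilon_m}{2}
=2^{n-1}\,\frac{(2+\sqrt2)^n-(2-\sqrt2)^n}{2\sqrt2}-4^{n-1}
=N_n-4^{n-1}.
\]
Consequently
\[
\dim\mathcal L\ \ge\ N_n-4^{n-1}-\Big(2^{n-1}-1-\binom n2\Big)+2n,
\]
and Proposition \ref{link} gives part (\ref{m1}) of Theorem \ref{main}.

\begin{remark}
For $n\ge2$ the element $\theta_3\cdots\theta_n[u_1^2,u_2^2]$ is nonzero. By
\eqref{small} and \eqref{theta} it is a Lie monomial of degree $3n-2$ in
$u_1,\dots,u_n$. So the construction also recovers Razmyslov's lower bound
$3n-2$ for the class of $B(n,4)$.
\end{remark}

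\subsection{Proof of (2)}

The upper bound is the theorem of Mann \cite{Mann}. For the lower bound put
$\lambda=4+2\sqrt2$. For $n=1,2,3,4$, part (\ref{m1}) gives the values $2$,
$8$, $46$, $327$, while $\lambda^n/7$ is smaller than $1$, $7$, $46$, $311$
respectively. For $n\ge5$ we have
\[
\frac{N_n}{\lambda^n}>0.176,\qquad
\frac{4^{n-1}+2^{n-1}}{\lambda^n}\le\frac{272}{\lambda^5}<0.019 .
\]
Hence $b(n)>0.157\,\lambda^n>\lambda^n/7$. This completes the proof of
Theorem \ref{main}.

\begin{remark}
Part (\ref{m1}) shows that
$\liminf_{n\to\infty}b(n)/\lambda^n\ge\sqrt2/8=0.1767\ldots$ For $n=2,3,4,5$
we have $N_n=8,\,56,\,384,\,2624$, and the ratios $b(n)/N_n$ are about $1.50$,
$1.23$, $1.10$ and $1.04$. This suggests that $\sqrt2/8$ is the true limit of
$b(n)/\lambda^n$. A proof would require an improvement of the constant in
Mann's upper bound, which we leave open.
\end{remark}

\begin{thebibliography}{99}

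\bibitem{BE} D. Benson, P. Etingof,
\textit{Symmetric tensor categories in characteristic 2}.
Adv. Math. 351, 2019, pp. 967--999.

\bibitem{BEO} D. Benson, P. Etingof, V. Ostrik,
\textit{New incompressible symmetric tensor categories in positive
characteristic}. Duke Math. J. 172, 2023, pp. 105--200.

\bibitem{Bur} W. Burnside,
\textit{On an unsettled question in the theory of discontinuous groups}.
Quart. J. Pure Appl. Math. 33, 1902, pp. 230--238.

\bibitem{Cou} K. Coulembier,
\textit{Monoidal abelian envelopes}.
Compos. Math. 157, 2021, pp. 1584--1609.

\bibitem{GN} N. D. Gupta, M. F. Newman,
\textit{The nilpotency class of finitely generated groups of exponent four}.
Lecture Notes in Math. 372, Springer, 1974, pp. 330--332.

\bibitem{Mann} A. J. S. Mann,
\textit{On the orders of groups of exponent four}.
J. London Math. Soc. (2) 26, 1982, pp. 64--76.

\bibitem{NO} M. F. Newman, E. A. O'Brien,
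\textit{Application of computers to questions like those of Burnside, II}.
Internat. J. Algebra Comput. 6, 1996, pp. 593--605.

\bibitem{Raz} Yu. P. Razmyslov,
\textit{On a problem of Hall and Higman}.
Izv. Akad. Nauk SSSR Ser. Mat. 42, 1978, pp. 833--847.

\bibitem{San} I. N. Sanov,
\textit{Solution of Burnside's problem for exponent 4}.
Leningrad State Univ. Annals, Math. Ser. 10, 1940, pp. 166--170.

\bibitem{VL} M. R. Vaughan-Lee,
\textit{The restricted Burnside problem}. Second Ed.,
Oxford University Press, 1993.

\bibitem{VZ} M. R. Vaughan-Lee, E. I. Zel'manov,
\textit{Bounds in the restricted Burnside problem}.
J. Austral. Math. Soc. Ser. A 67, 1999, pp. 261--271.

\bibitem{Ven} S. Venkatesh,
\textit{Hilbert basis theorem and finite generation of invariants in symmetric
tensor categories in positive characteristic}.
Int. Math. Res. Not. 2016, no. 16, pp. 5106--5133.

\end{thebibliography}

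\end{document}
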